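\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,enumerate}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}[theorem]{Question}

\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\h}{\mathcal H}
\newcommand{\bh}{\mathfrak B(\h)}
\newcommand{\Ca}{\mathbf C}
\newcommand{\Sig}{\mathbf\Sigma^1_2}
\newcommand{\one}{\mathbf 1}

\title[Topological conjugacy of Hilbert space operators]
{Topological conjugacy of Hilbert space operators:\\
the exact complexity of the classification problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

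\begin{abstract}
Two operators on a separable Hilbert space are topologically conjugate if some
homeomorphism of the space intertwines them. We determine the complexity of the
corresponding classification problem.
\begin{enumerate}[(i)]
\item Topological conjugacy is a complete $\Sig$ equivalence relation. In
particular, it is neither analytic nor coanalytic, and it is strictly more
complicated than similarity.
\item The whole complexity is carried by invertible operators which are chaotic,
mixing and frequently hypercyclic, with $\|T\|$ and $\|T^{-1}\|$ as close to $1$
as one wishes.
\item The conjugacy class of a single such operator can be a $\Sig$-complete set.
\end{enumerate}
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{General overview}
Throughout, $\h$ is a complex separable Hilbert space of infinite dimension, and
$\bh$ is the set of bounded operators on $\h$. Two operators $T,T'\in\bh$ are
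\emph{topologically conjugate}, in symbols $T\cong T'$, if there is a
homeomorphism $h$ of $\h$ such that $h\circ T=T'\circ h$. Since $h$ need not be
linear, this is the natural notion of isomorphism when operators are viewed as
dynamical systems, as they are in \cite{BM} and \cite{GEP}. We are concerned with
the following problem: \emph{can operators be classified up to topological
conjugacy?}

In finite dimension, this problem is the subject of a classical paper of Kuiper
and Robbin \cite{KR}. They solved it for operators having no root of unity as an
eigenvalue, and reduced the general case to that of periodic operators, where
Cappell and Shaneson \cite{CS} later found real matrices which are conjugate
without being similar. In infinite dimension, Hou, Liao and Cao \cite{HLC} set
the goal of a complete classification of bounded operators up to topological
conjugacy. They achieved it for the non-zero multiples of the backward shift $B$
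on $\ell_p$, showing for instance that $2B\cong 4B$. Diagonal operators have
recently been studied by Xin and Hou \cite{XH}. These are the results closest to
ours that we know of. They deal with special families, and the general problem
has remained open.

Descriptive set theory gives a precise meaning to the difficulty of such a
problem. For example, unitary equivalence of operators is a Borel relation
(\cite{DG}, \cite{HT}). Isomorphism of ergodic transformations \cite{FRW} and
conjugacy of Cantor minimal systems \cite{DGKKK} are analytic and not Borel, and
isomorphism of separable Banach spaces is as complicated as an analytic
equivalence relation can be \cite{FLR}. Most classification problems which have
been analysed in this way are analytic (see the survey \cite{MR}). So are
similarity of operators and conjugacy of compact metrizable dynamical systems.

For topological conjugacy of operators, a count of quantifiers only gives the
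upper bound $\Sig$, because a homeomorphism of $\h$ need not have a modulus of
continuity. One could expect linearity to make this bound very crude. We show
that it is optimal, even among operators with the strongest chaotic properties.

For $M>1$, let $\mathfrak F_M(\h)$ be the set of all invertible $T\in\bh$ with
$\|T\|\le M$ and $\|T^{-1}\|\le M$ such that
\[
\sum_{n\in\Z}\|T^nx\|<\infty\qquad\text{for a dense set of vectors }x\in\h .
\]
Such an operator satisfies the Frequent Hypercyclicity Criterion, and so does its
inverse. Hence it is chaotic, topologically mixing and frequently hypercyclic
\cite[Ch.~9]{GEP}. We write $\Ca=\{0,1\}^\N$ for the Cantor space.

\begin{theorem}\label{main}
Let $M>1$, and let $E$ be a $\Sig$ equivalence relation on $\Ca$. There is a map
$z\mapsto T_z$ from $\Ca$ into $\mathfrak F_M(\h)$, continuous for the strong
operator topology, such that
\[
z\,E\,z'\iff T_z\cong T_{z'}\qquad\text{for all }z,z'\in\Ca .
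\]
Moreover, when $z\,E\,z'$, the conjugacy $h$ can be chosen so that
$h(\alpha x)=\alpha h(x)$ and $\frac1{100}\|x\|\le\|h(x)\|\le100\|x\|$ for all
$\alpha\in\C$ and $x\in\h$.
\end{theorem}

\begin{corollary}\label{complete}
Topological conjugacy on $\bh$ is a complete $\Sig$ equivalence relation. For
every $M>1$, there is an operator in $\mathfrak F_M(\h)$ whose conjugacy class is
$\Sig$-complete.
\end{corollary}

So the classification problem has a negative answer. No Borel assignment of
countable structures, compact dynamical systems, Banach spaces or separable
C$^*$-algebras, each considered up to isomorphism, can be a complete invariant
for $\cong$, since $\cong$ would then be analytic. On the other hand, similarity
of operators and conjugacy of compact systems are both Borel reducible to
topological conjugacy of chaotic operators.

Let us describe the proof. The assertion $z\,E\,z'$ has the form ``there is a
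witness outside some analytic set $F$''. We first make it linear: it holds if and
only if some measure $\mu$ not charging $F$ has ``boundary''
$\delta_{z'}-\delta_z$. We then express the condition $|\mu|(F)=0$ as the
continuity of a certain function on a non-compact subset of $\ell_2$. The
operator $T_z$ is the shift on a Hilbert space of sequences. The norm of this
space is designed so that, at widely separated times, an orbit can be small only
if certain linear equations almost hold. Given a witness, we write down a
conjugacy as an explicit non-linear shear. Given a conjugacy, we recover a
measure from the images of a few test orbits.

\subsection{Background and notations}
We put $\N=\{0,1,2,\dots\}$. The space $\bh$ carries the standard Borel structure
generated by the strong operator topology, and each of its closed balls is Polish
for this topology.

Our reference for descriptive set theory is \cite{Ke}. A subset of a standard
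Borel space $X$ is $\Sig$ if it is the projection of a coanalytic subset of
$X\times\N^\N$. A $\Sig$ set is \emph{$\Sig$-complete} if every $\Sig$ subset of
$\Ca$ is a continuous preimage of it. Such a set is neither analytic nor
coanalytic. An equivalence relation $E$ is \emph{Borel reducible} to an
equivalence relation $E'$ if there is a Borel map $\varphi$ such that
$z\,E\,z'\Leftrightarrow\varphi(z)\,E'\,\varphi(z')$. A \emph{complete $\Sig$
equivalence relation} is a $\Sig$ equivalence relation to which every $\Sig$
equivalence relation on a standard Borel space is Borel reducible.

The number $M>1$ and the relation $E$ of Theorem \ref{main} are fixed until
Section \ref{END}. The letter $C$ denotes constants depending only on $M$.

\subsection{Organization of the paper}
Section \ref{DST} contains the upper bound and the translation of $E$ into the
language of measures. The operators are defined in Section \ref{OPS}. The two
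implications of Theorem \ref{main} are proved in Sections \ref{YES} and \ref{NO},
and the pieces are put together in Section \ref{END}. Some open problems are
listed in Section \ref{QUESTIONS}.

\section{Descriptive set-theoretic preliminaries}\label{DST}

\subsection{The upper bound}
The following computation is standard.

\begin{fact}\label{upper}
The relation $\cong$ is $\Sig$ in $\bh\times\bh$.
\end{fact}

\begin{proof}
Let $(y_n)$ be a dense sequence in $\h$, and let $n(x,r)$ be the least $n$ such
that $\|y_n-x\|<2^{-r}$. For $a\in\h^\N$, set $h_a(x):=\lim_ra_{n(x,r)}$ if this
limit exists, and $h_a(x):=0$ otherwise. The map $(a,x)\mapsto h_a(x)$ is Borel.
Call $a$ a \emph{code} if, for every $x\in\h$, the diameter of
$\{a_n;\ \|y_n-x\|<2^{-r}\}$ tends to $0$ as $r\to\infty$. The codes form a
coanalytic set, and the continuous self-maps of $\h$ are exactly the maps $h_a$
where $a$ is a code. Now $T\cong T'$ if and only if there are codes $a,b$ such
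that $h_a(h_b(x))=h_b(h_a(x))=x$ and $h_a(Tx)=T'h_a(x)$ for all $x\in\h$. This
condition is coanalytic in $(T,T',a,b)$.
\end{proof}

\subsection{From witnesses to measures}
Let $\Omega:=\Ca\times\Ca\times\Ca$, with a compatible ultrametric taking its
values in $\{0\}\cup\{2^{-n};\ n\in\N\}$. Since $\N^\N$ is homeomorphic to a
proper $G_\delta$ subset of $\Ca$, there is a non-empty analytic set
$F\subseteq\Omega$ such that
\begin{equation}\label{witness}
z\,E\,z'\iff\exists w\in\Ca\ :\ (z,z',w)\notin F .
\end{equation}

Let $\mathcal A$ be the countable algebra of clopen subsets of $\Omega$. A
\emph{bounded} finitely additive function $\mu:\mathcal A\to\C$ extends uniquely
to a complex Borel measure, and we identify the two. For any finitely additive
$\mu$ and any clopen set $B\subseteq\Ca$, put
\[
\partial\mu(B):=\mu(\Ca\times B\times\Ca)-\mu(B\times\Ca\times\Ca).
\]
Thus $\partial\mu(\Ca)=0$ and $\partial\delta_{(z,z',w)}=\delta_{z'}-\delta_z$.
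When $\mu$ is a measure, the same formula defines a Borel measure $\partial\mu$.
The next fact replaces $E$ by a linear condition. It is in the spirit of
Rosendal's reduction of equivalence relations to ideals \cite{Ro}.

\begin{fact}\label{boundary}
Let $\mu$ be a complex Borel measure on $\Omega$ with $|\mu|(F)=0$. If
$\partial\mu=\lambda(\delta_{z'}-\delta_z)$ for some $\lambda\ne0$, then
$z\,E\,z'$.
\end{fact}

\begin{proof}
The measure $|\mu|$ is carried by a $K_\sigma$ set $K\subseteq\Omega\setminus F$.
The projection of $K$ on the first two coordinates is a $K_\sigma$ subset of $E$,
so the equivalence relation it generates is $K_\sigma$ and contained in $E$. Let
$W$ be the class of $z$ for this relation. Then $W$ is Borel, and
$\one_W(\omega_1)=\one_W(\omega_2)$ for every $\omega\in K$. Hence
$0=\partial\mu(W)=\lambda(\one_W(z')-1)$, that is, $z'\in W$.
\end{proof}

\subsection{How to test that a measure does not charge $F$}

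\begin{lemma}\label{tests}
There are a unit vector $e\in\ell_2$ and a sequence $(x_i,A_i)_{i\in\N}$ in
$\ell_2\times\mathcal A$ such that $\langle x_i,e\rangle=1$ and $\|x_i\|\le2$ for
all $i$, every $A\in\mathcal A$ is equal to $A_i$ for infinitely many $i$, and
the following properties hold.
\begin{enumerate}[\rm(a)]
\item If $\omega\in\Omega\setminus F$, if $i_r\to\infty$ and if
$\omega\in A_{i_r}$ for all $r$, then $(x_{i_r})$ does not converge in norm.
\item Let $\mu:\mathcal A\to\C$ be finitely additive. Assume that there is a
bounded sequence of scalars $(t_i)$ such that
\begin{enumerate}
\item[\rm(b1)] for each $A\in\mathcal A$, $t_i\to\mu(A)$ as $i\to\infty$ along
$\{i;\ A_i=A\}$;
\item[\rm(b2)] $(t_{i_r})$ converges whenever $i_r\to\infty$ and $(x_{i_r})$
converges in norm.
\end{enumerate}
Then $\mu$ is a complex measure and $|\mu|(F)=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
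Let $\psi:\N^\N\to F$ be continuous and onto. For a finite sequence of integers
$s$ of length $|s|$, set
\[
F_s:=\psi\bigl(\{\gamma;\ \gamma(j)\le s(j)\text{ for all }j<|s|\}\bigr),
\qquad O_s:=\{\omega;\ \operatorname{dist}(\omega,F_s)\le2^{-|s|}\}.
\]
Each $O_s$ is clopen, $O_\emptyset=\Omega$, and $O_s$ decreases when $s$ is
extended. For $\beta\in\N^\N$, the set $K_\beta:=\psi(\{\gamma;\ \gamma\le\beta\})$
is a compact subset of $F$, and
\begin{equation}\label{Kbeta}
\bigcap_nO_{\beta|n}=K_\beta .
\end{equation}
Indeed, if $\omega$ belongs to the intersection, then $\omega=\lim\psi(\gamma_n)$
with $\gamma_n(j)\le\beta(j)$ for $j<n$, and a subsequence of $(\gamma_n)$
converges to some $\gamma\le\beta$. The other inclusion is clear.

Let $(s_i,A_i)_{i\in\N}$ list all pairs $(s,A)$ with $A\in\mathcal A$ and
$A\subseteq O_s$, each pair appearing infinitely often. Take vectors $e_s$ and
$e'_i$ forming together an orthonormal family of $\ell_2$, and put
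$e:=e_\emptyset$ and
\[
x_i:=\sum_{j=0}^{|s_i|}2^{-j}e_{s_i|j}+2^{-|s_i|}e'_i .
\]
If $i_r\to\infty$, then $(x_{i_r})$ converges if and only if
\begin{equation}\label{branch}
\text{there is $\beta\in\N^\N$ such that, for each $n$, $s_{i_r}$ extends
$\beta|n$ for all large $r$.}
\end{equation}
Sufficiency is clear. Conversely, convergence forces
$\langle x_{i_r},e'_{i_r}\rangle\to0$, that is, $|s_{i_r}|\to\infty$. Moreover,
$\|x_i-x_{i'}\|\ge2^{-n}$ as soon as $s_i|n$ and $s_{i'}|n$ are defined and
distinct. This gives \eqref{branch}.

(a) If $(x_{i_r})$ were convergent, \eqref{branch} and \eqref{Kbeta} would give
$\omega\in K_\beta\subseteq F$.

(b) By (b1), $\mu$ is bounded, so it is a measure. Fix $\beta\in\N^\N$ and
$A\in\mathcal A$. By (b1) again, we can choose $i_0<i_1<\cdots$ such that
$|t_{i_r}-\mu(A_{i_r})|\le2^{-r}$ and
\[
(s_{i_{2n}},A_{i_{2n}})=(\beta|n,\,A\cap O_{\beta|n}),\qquad
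(s_{i_{2n+1}},A_{i_{2n+1}})=(\beta|n,\,\emptyset).
\]
By \eqref{branch} and (b2), the sequence $(t_{i_r})$ converges. Its even terms
tend to $\mu(A\cap K_\beta)$ and its odd terms tend to $0$. As $A$ is arbitrary,
it follows that $|\mu|(K_\beta)=0$ for every $\beta$.

We conclude as in the proof of Choquet's capacitability theorem
\cite[Section~30]{Ke}. Suppose that $|\mu|(F)>c>0$. Each $F_s$ is the increasing
union of the analytic sets $F_{s^\frown n}$, $n\in\N$, so one can construct
$\beta$ with $|\mu|(F_{\beta|n})>c$ for all $n$. Then $|\mu|(K_\beta)\ge c$ by
\eqref{Kbeta}, a contradiction.
\end{proof}

\section{A family of shifts: basic facts}\label{OPS}

\subsection{Definitions and setting}
We keep the sequence $(x_l,A_l)_{l\in\N}$ of Lemma \ref{tests}. Let
$(B_l)_{l\in\N}$ list the clopen subsets of $\Ca$, each of them infinitely often.
Let $\mathcal M$ be the space of all finitely additive $\mu:\mathcal A\to\C$ such
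that
\[
\|\mu\|^2:=\sum_{l\ge0}4^{-l}\bigl(|\mu(A_l)|^2+|\partial\mu(B_l)|^2\bigr)<\infty .
\]
This is a separable Hilbert space, each evaluation $\mu\mapsto\mu(A)$ is
continuous on it, and $\|\delta_\omega\|\le2$ for all $\omega\in\Omega$. Set
$\mathcal U:=\ell_2\oplus\C$ and $\mathcal D:=\C\oplus\mathcal M$. For $l\in\N$
and $z\in\Ca$, define linear maps
\begin{align*}
G_l&:\mathcal U\to\mathcal U, & G_l(m,\tau)&:=(4^lm,\,2^l\tau),\\
\Lambda_l&:\mathcal D\to\mathcal U, &
\Lambda_l(\lambda,\mu)&:=(\lambda x_l,\,\mu(A_l)),\\
\pi^z_l&:\mathcal D\to\C, &
\pi_l^z(\lambda,\mu)&:=\lambda\one_{B_l}(z)-\partial\mu(B_l).
\end{align*}
We have $\|G_l\|=4^l$, $\|\Lambda_l\|\le2^{l+1}$ and $\|\pi_l^z\|\le2^{l+1}$.

Put $n_l:=100^l$ and $\theta(k):=M^{-|k|}$. For a sequence $v=(v(k))_{k\in\Z}$
with values in a Hilbert space and for $c\in\Z$, let
\[
[v]_c:=\Bigl(\sum_{k\in\Z}\theta(k-c)^2\,\|v(k)\|^2\Bigr)^{1/2}.
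\]
The shift $S$ is defined by $Sv(k):=v(k-1)$. Note that
\begin{equation}\label{shift}
[S^pv]_c=[v]_{c-p}\le M^{|p|}\,[v]_c\qquad(p\in\Z).
\end{equation}

A \emph{configuration} is a family $\xi=(u_l,d_l)_{l\in\N}$ of sequences
\[
u_l=(m_l,\tau_l):\Z\to\mathcal U,\qquad d_l=(\lambda_l,\mu_l):\Z\to\mathcal D .
\]
We call $(u_l(k),d_l(k))$ the \emph{entry} of $\xi$ at \emph{level} $l$ and
\emph{position} $k$, and we say that $\xi$ is \emph{finite} if it has finitely
many non-zero entries. The shift acts on configurations level by level. For each
$l$, consider the six quantities
\begin{align*}
V_l(\xi)&:=2^{-l}\,[(u_l,d_l)]_0, & P_l(\xi)&:=[\pi_l^zd_l]_{-2n_l},\\
U_l(\xi)&:=[G_l(u_l-u_{l+1})]_{n_l}, &
Q_l(\xi)&:=[G_l(u_l-\Lambda_lS^{8n_l}d_l)]_{4n_l},\\
D_l(\xi)&:=2^l\,[d_l-d_{l+1}]_{-n_l}, & R_l(\xi)&:=4^l\,[m_{l+1}]_{4n_l},
\end{align*}
and let $\|\xi\|_{z,l}^2$ be the sum of their squares. Only $P_l$ depends on $z$.
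By \eqref{shift}, there are constants $C_l$ such that
\begin{equation}\label{local}
\|\xi\|_{z,l}\le C_l\bigl([(u_l,d_l)]_0+[(u_{l+1},d_{l+1})]_0\bigr).
\end{equation}

\begin{definition}
We denote by $X_z$ the space of all configurations $\xi$ such that
$\|\xi\|_z^2:=\sum_{l\ge0}\|\xi\|^2_{z,l}<\infty$, and by $S_z$ the shift acting
on $X_z$.
\end{definition}

Because of the terms $V_l$, each entry of $\xi$ is a continuous function of
$\xi\in X_z$. By Fatou's lemma, $X_z$ is therefore a Hilbert space. By
\eqref{shift}, $S_z$ is invertible and $\|S_z^{\pm1}\|\le M$.

Informally, the terms $U_l$ and $D_l$ force a small orbit to copy its entries
from one level to the next, $P_l$ checks the boundary equation on $B_l$, and
$Q_l$ compares $\tau$ with $\mu(A_l)$. The delay $8n_l$ in $Q_l$ is essential. It
will force infinitely many test orbits to read one and the same measure.

\subsection{Truncations}
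Let $\mathcal T:=\{0\}\cup\{n_j;\ j\in\N\}$. For $J,L\in\N$, let $\Pi_J\xi$ be
obtained from $\xi$ by erasing the entries at positions $|k|>8n_J$, and let
$\Theta_L\xi$ be obtained by erasing the entries at levels $l>L$.

\begin{lemma}\label{position}
For all $\xi\in X_z$, $J\in\N$ and $s\in\mathcal T$, we have
$\|S^{-s}\Pi_J\xi\|_z\le C\,\|S^{-s}\xi\|_z$. Consequently, $\Pi_J\xi\to\xi$
weakly in $X_z$ as $J\to\infty$.
\end{lemma}

\begin{proof}
Write $\eta:=S^{-s}\xi=(u_l,d_l)_l$. Then $S^{-s}\Pi_J\xi=\one_I\eta$, where
$I:=\{k;\ |k+s|\le8n_J\}$. Multiplication by $\one_I$ does not increase any of
the six quantities except possibly $Q_l$. Fix $l$ and $k$, and put
\[
k':=k-8n_l,\qquad a:=\theta(k-4n_l)\,G_lu_l(k),\qquad
b:=\theta(k-4n_l)\,G_l\Lambda_ld_l(k').
\]
Position $k$ contributes $\|a-b\|^2$ to $Q_l(\eta)^2$, and
$\|\one_I(k)a-\one_I(k')b\|^2$ to $Q_l(\one_I\eta)^2$. In all cases,
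\[
\|\one_I(k)a-\one_I(k')b\|\le\|a-b\|+\min(\|a\|,\|b\|).
\]

-- If $k\le\frac32n_l$, then $|k-4n_l|\ge|k|+n_l$, so that
$\|a\|\le4^lM^{-n_l}\theta(k)\|u_l(k)\|\le C2^{-l}\theta(k)\|u_l(k)\|$.

-- If $k'\ge-\frac32n_l$, then $|k-4n_l|=|k'+4n_l|\ge|k'|+n_l$, and likewise
$\|b\|\le C2^{-l}\theta(k')\|d_l(k')\|$.

-- Otherwise, both $k$ and $-k'$ lie in $(\frac32n_l,\frac{13}2n_l)$. We claim
that $\one_I(k)=\one_I(k')$, so that the contribution does not increase. If
$\max(s,n_l)\le n_J$, then $k,k'\in I$. If not, then $\max(s,n_l)\ge100n_J$.
Since either $s\le n_l$ or $s\ge100n_l$, both $|k+s|$ and $|k'+s|$ are at least
$\frac12\max(s,n_l)$, and hence $k,k'\notin I$.

Summing over $k$, we get $Q_l(\one_I\eta)\le Q_l(\eta)+CV_l(\eta)$, and the
inequality follows. In particular, $(\Pi_J\xi)$ is bounded in the Hilbert space
$X_z$. Since it converges to $\xi$ entrywise, it converges to $\xi$ weakly.
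\end{proof}

\begin{fact}\label{level}
Assume that $\xi\in X_z$ is supported on finitely many positions. There is a
sequence $\varepsilon_L\to0$ such that, for all $L\in\N$ and $s\ge0$,
\[
\|S^{-s}(\xi-\Theta_L\xi)\|_z^2\le
\sum_{l>L}\|S^{-s}\xi\|_{z,l}^2+4^L\,[d_{L+1}]_{s-n_L}^2+\varepsilon_L .
\]
Moreover, $\Theta_L\xi\to\xi$ in $X_z$.
\end{fact}

\begin{proof}
Let $\eta:=S^{-s}(\xi-\Theta_L\xi)$. We have $\|\eta\|_{z,l}=0$ for $l<L$, and
$\|\eta\|_{z,l}=\|S^{-s}\xi\|_{z,l}$ for $l>L$. For $l=L$, the only possibly
non-zero quantities are
\begin{gather*}
D_L(\eta)=2^L[d_{L+1}]_{s-n_L},\\
U_L(\eta)=[G_Lu_{L+1}]_{s+n_L},\qquad R_L(\eta)=4^L[m_{L+1}]_{s+4n_L}.
\end{gather*}
Since $V_l(\xi)\le\|\xi\|_z$, the entries of $\xi$ at level $l$ are $O(2^l)$. So
$U_L(\eta)$ and $R_L(\eta)$ are $O(8^LM^{-n_L})$, uniformly in $s\ge0$. This
gives the inequality. For $s=0$ we also have $D_L(\eta)=O(4^LM^{-n_L})$, whence
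the last assertion.
\end{proof}

\begin{proposition}\label{chaotic}
The finite configurations are dense in $X_z$, and each of them satisfies
$\sum_{n\in\Z}\|S^n\xi\|_z<\infty$.
\end{proposition}

\begin{proof}
A closed linear subspace is weakly closed, so density follows from Lemma
\ref{position} and Fact \ref{level}. If $\xi$ is finite, then
$\|S^n\xi\|_z=O(M^{-|n|})$ by \eqref{local}.
\end{proof}

\section{How to be conjugate}\label{YES}

\begin{proposition}\label{yes}
If $z\,E\,z'$, there is a homeomorphism $h:X_z\to X_{z'}$ such that
$h\circ S_z=S_{z'}\circ h$. It satisfies $h(\alpha\xi)=\alpha h(\xi)$ and
$\frac1{100}\|\xi\|_z\le\|h(\xi)\|_{z'}\le100\|\xi\|_z$.
\end{proposition}

By \eqref{witness}, we may fix $\omega=(z,z',w)\in\Omega\setminus F$. Put
$c_i:=\delta_\omega(A_i)\in\{0,1\}$. The linear substitution
$\mu\mapsto\mu+\lambda\delta_\omega$ takes care of the terms $P_l$, because
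\begin{equation}\label{pin}
\pi_l^{z'}(\lambda,\mu+\lambda\delta_\omega)=\pi_l^z(\lambda,\mu).
\end{equation}
However, it creates an error $c_l\lambda$ in $Q_l$. The next lemma provides a
non-linear correction of this error.

\subsection{The non-linear correction}
Let $\mathcal X:=(\ell_2\times\C)^\N$, with the product of the norm topologies.
For $\zeta=(m_l,\lambda_l)_{l\in\N}\in\mathcal X$, set
\[
\Delta_l:=\|m_l-m_{l+1}\|\qquad\text{and}\qquad
\Gamma_l:=\|m_l-\lambda_lx_l\|+\|m_{l+1}\|.
\]

\begin{lemma}\label{shear}
There are continuous functions $\Phi_l:\mathcal X\to\C$, $l\in\N$, such that
$\Phi_l(\alpha\zeta)=\alpha\Phi_l(\zeta)$ for all $\alpha\in\C$, and
\[
|\Phi_l|\le2\|m_l\|,\qquad|\Phi_l-\Phi_{l+1}|\le40\cdot2^l\Delta_l,\qquad
|\Phi_l-c_l\lambda_l|\le40\cdot2^l\,\Gamma_l .
\]
\end{lemma}

\begin{proof}
Put $a_l=b_l:=0$ if $m_l=0$, and otherwise
\[
a_l:=\Bigl(1-2^{l+3}\frac{\Gamma_l}{\|m_l\|}\Bigr)^+,\qquad
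b_l:=\Bigl(1-2^{l+3}\frac{\Delta_l}{\|m_l\|}\Bigr)^+ .
\]
Since $\Gamma_l+\Delta_l\ge\|m_l\|$, we have $a_lb_l=0$. So at most one term is
non-zero in the sum
\begin{equation}\label{Phi}
\Phi_l:=\sum_{i\ge l}b_l\cdots b_{i-1}\,a_i\,c_i\lambda_i .
\end{equation}
Homogeneity is clear, and $\Phi_l=a_lc_l\lambda_l+b_l\Phi_{l+1}$.

Suppose that the term of index $i$ in \eqref{Phi} is non-zero. Then
$\Delta_j\le2^{-j-3}\|m_j\|$ for $l\le j<i$, and
$\|m_i-\lambda_ix_i\|\le2^{-i-3}\|m_i\|$. Hence
$\|m_j\|\le\exp(\frac14)\|m_l\|\le\frac43\|m_l\|$ for $l\le j\le i$, and by
summation
\begin{equation}\label{chain}
\|m_j-\lambda_ix_i\|\le\tfrac13\,2^{-j}\|m_l\|\qquad(l\le j\le i).
\end{equation}
Since $\|x_i\|\ge1$, the case $j=l$ gives $|\Phi_l|\le2\|m_l\|$.

If $b_l>0$, then $a_l=0$ and $\|m_{l+1}\|\le\frac98\|m_l\|$, so
$|\Phi_l-\Phi_{l+1}|=(1-b_l)|\Phi_{l+1}|\le18\cdot2^l\Delta_l$. If $b_l=0$, then
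$\|m_l\|\le2^{l+3}\Delta_l$, so
$|\Phi_l|+|\Phi_{l+1}|\le4\|m_l\|+2\Delta_l\le34\cdot2^l\Delta_l$. This proves
the second inequality.

For the third one, note that $|\lambda_l|\le\|m_l\|+\Gamma_l$. If $a_l>0$, then
$b_l=0$ and $|\lambda_l|\le\frac98\|m_l\|$, so
$|\Phi_l-c_l\lambda_l|\le(1-a_l)|\lambda_l|\le9\cdot2^l\Gamma_l$. If $a_l=0$,
then $\|m_l\|\le2^{l+3}\Gamma_l$, so
$|\Phi_l|+|\lambda_l|\le3\|m_l\|+\Gamma_l\le25\cdot2^l\Gamma_l$.

It remains to prove that $\Phi_l$ is continuous at a given point $\zeta$. If
$m_l=0$, this follows from the first inequality, so assume that $m_l\ne0$. Each
term of \eqref{Phi} is continuous at $\zeta$. This is clear for the term of index
$i$ if $m_l,\dots,m_i$ are all non-zero. If $j\in(l,i]$ is the first index with
$m_j=0$, then $b_{j-1}$ vanishes near $\zeta$, and so does the term.

So it is enough to show that all but finitely many terms vanish on a common
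neighborhood of $\zeta$. Otherwise, there are
$\zeta^r=(m_j^r,\lambda_j^r)_j\to\zeta$ and $i_r\to\infty$ such that the term of
index $i_r$ is non-zero at $\zeta^r$. In particular $c_{i_r}=1$, that is,
$\omega\in A_{i_r}$. Put $y_r:=\lambda^r_{i_r}x_{i_r}$. By \eqref{chain},
\[
\limsup_{r\to\infty}\|y_r-m_j\|\le\tfrac13\,2^{-j}\|m_l\|\qquad
\text{for every }j\ge l .
\]
Letting $j\to\infty$, we see that $(y_r)$ is a Cauchy sequence. Taking $j=l$, we
see that its limit $y$ is non-zero. Now $\lambda^r_{i_r}=\langle y_r,e\rangle$
tends to $\langle y,e\rangle$, which is non-zero because
$\|y_r\|\le2|\lambda_{i_r}^r|$. Hence $(x_{i_r})$ converges. As $\omega\notin F$,
this contradicts Lemma \ref{tests}~(a).
\end{proof}

\subsection{The conjugacy}

\begin{proof}[Proof of Proposition \ref{yes}]
Given a configuration $\xi=(m_l,\tau_l,\lambda_l,\mu_l)_l$, set
\[
\varphi_l(k):=\Phi_l\Bigl(\bigl(m_j(k),\,\lambda_j(k-8n_j)\bigr)_{j\in\N}\Bigr)
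\]
and
\[
h(\xi):=\bigl(m_l,\ \tau_l+\varphi_l,\ \lambda_l,\
\mu_l+\lambda_l\delta_\omega\bigr)_{l\in\N}.
\]
The map $h$ is homogeneous, commutes with $S$, and is continuous for entrywise
convergence. It does not change the sequences $m_l$ and $\lambda_l$, so it is a
bijection of the set of all configurations, whose inverse is obtained by changing
the two signs.

We now view $\|\xi\|_z$ as the $\ell_2$-norm of a countable family of
\emph{blocks}. There are five blocks for each pair $(l,k)$, namely the weighted
vectors contributed by position $k$ to $V_l$, to $U_l$, to $D_l$, to $P_l$, and
to $Q_l$ and $R_l$ taken together. Let us compare the blocks of $\xi$ for
$\|\cdot\|_z$ with those of $h(\xi)$ for $\|\cdot\|_{z'}$, leaving out the common
factor $\theta(\cdot)$.
\begin{itemize}
\item[--] The $V$-block changes by at most
$2^{-l}(2\|m_l(k)\|+2|\lambda_l(k)|)$.
\item[--] The $U$-block changes by
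$2^l|\varphi_l(k)-\varphi_{l+1}(k)|\le40\cdot4^l\|m_l(k)-m_{l+1}(k)\|$.
\item[--] The $D$-block changes by at most
$2\cdot2^l|\lambda_l(k)-\lambda_{l+1}(k)|$.
\item[--] The $P$-block is unchanged, by \eqref{pin}.
\item[--] The $(Q,R)$-block changes by
$2^l|\varphi_l(k)-c_l\lambda_l(k-8n_l)|$, which is at most
\[
40\cdot4^l\bigl(\|m_l(k)-\lambda_l(k-8n_l)x_l\|+\|m_{l+1}(k)\|\bigr).
\]
\end{itemize}
Thus $h$ multiplies the norm of each block by at most $1+40\sqrt2<100$, and the
same holds for $h^{-1}$. So $h$ maps $X_z$ onto $X_{z'}$ and satisfies the
announced inequalities.

Finally, let $\xi^r\to\xi$ in $X_z$. Given $\varepsilon>0$, there is a finite set
of indices outside which the blocks of $\xi$, and those of each $\xi^r$, have
$\ell_2$-norm at most $\varepsilon$. The same then holds for $h(\xi)$ and
$h(\xi^r)$, with $100\varepsilon$. Moreover, each block of $h(\xi^r)$ tends to
the corresponding block of $h(\xi)$. Hence $h(\xi^r)\to h(\xi)$ in $X_{z'}$. The
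same argument applies to $h^{-1}$.
\end{proof}

\section{How \emph{not} to be conjugate}\label{NO}

\begin{proposition}\label{no}
If there is a homeomorphism $h:X_z\to X_{z'}$ such that
$h\circ S_z=S_{z'}\circ h$, then $z\,E\,z'$.
\end{proposition}

Nothing is known about $h$ beyond continuity. So we first describe, in purely
dynamical terms, the part of the linear structure which will be needed.

\subsection{Limit entries}
Let
\[
Y_z:=\{\xi\in X_z;\ S^{-n_j}\xi\to0\text{ as }j\to\infty\},\qquad
\|\xi\|_{Y_z}:=\sup_{s\in\mathcal T}\|S^{-s}\xi\|_z ,
\]
and for a clopen set $B\subseteq\Ca$, let
\[
Y_z(B):=\bigl\{\xi\in Y_z;\ S^{-2n_j}\xi\to0\text{ as }j\to\infty
\text{ along }\{j;\ B_j=B\}\bigr\}.
\]
These linear spaces are invariant under $S^{\pm1}$ and contain the finite
configurations. By \eqref{shift}, we have
$D_j(S^{-n_j}\xi)=2^j[d_j-d_{j+1}]_0$, and hence
\[
\|d_j(k)-d_{j+1}(k)\|\le M^{|k|}\,2^{-j}\,\|S^{-n_j}\xi\|_z .
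\]
So for $\xi\in Y_z$ and $k\in\Z$, the limit
\[
d_\infty(k)=(\lambda_\infty(k),\mu_\infty(k)):=\lim_{j\to\infty}d_j(k)
\]
exists in $\mathcal D$, it is a bounded linear function of $\xi\in Y_z$, and
\begin{equation}\label{rate}
\|d_j(k)-d_\infty(k)\|=o(2^{-j}).
\end{equation}
Similarly, $P_j(S^{-2n_j}\xi)=[\pi_j^zd_j]_0$. As the functional $\pi_j^z$
depends on $j$ only through $B_j$, it follows that
\begin{equation}\label{pinned}
\xi\in Y_z(B)\ \Longrightarrow\
\partial\mu_\infty(k)(B)=\lambda_\infty(k)\one_B(z)\quad\text{for all }k\in\Z .
\end{equation}

For $d\in\mathcal D$, let $f_d$ be the configuration whose entry at position $0$
is $(0,d)$ at every level, and whose other entries vanish. We will use the
following observation several times:
\begin{equation}\label{gaps}
\begin{minipage}{0.82\textwidth}
each of $n_l$, $2n_l$, $4n_l$ is at distance at least $n_l/2$ from every other
element of $\{0\}\cup\{n_j,2n_j,4n_j;\ j\in\N\}$.
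\end{minipage}
\end{equation}

\begin{fact}\label{column}
For every $d=(\lambda,\mu)\in\mathcal D$, the configuration $f_d$ belongs to
$Y_z$. If $\partial\mu(B)=\lambda\one_B(z)$, it belongs to $Y_z(B)$.
\end{fact}

\begin{proof}
For every $s\in\Z$,
\[
\|S^{-s}f_d\|_z^2=\tfrac43\,\theta(s)^2\|d\|^2
+\sum_{l}\theta(2n_l-s)^2|\pi_l^zd|^2
+\sum_l\theta(4n_l-s)^2\|G_l\Lambda_ld\|^2 .
\]
Let $s\in\{0,n_j,2n_j\}$. By \eqref{gaps}, the terms of index $l$ are at most
$4\cdot64^lM^{-n_l}\|d\|^2$, with the single exception of the term $|\pi_j^zd|^2$
when $s=2n_j$. This exceptional term vanishes if $B_j=B$ and
$\partial\mu(B)=\lambda\one_B(z)$. The result follows by dominated convergence.
\end{proof}

The next lemma shows that the non-vanishing of $\lambda_\infty$ is a topological
property of $\xi$.

\begin{lemma}\label{closure}
The closure of $Y_z(\Ca)$ in the normed space $Y_z$ is equal to
\[
\{\xi\in Y_z;\ \lambda_\infty(k)=0\text{ for all }k\in\Z\}.
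\]
\end{lemma}

\begin{proof}
Denote the closure by $\overline Y$. By \eqref{pinned} with $B=\Ca$, each
$\lambda_\infty(k)$ vanishes on $Y_z(\Ca)$, and hence on $\overline Y$.

Conversely, let $\xi\in Y_z$ satisfy $\lambda_\infty=0$. By Lemma \ref{position},
the configurations $\Pi_J\xi$ form a bounded sequence in $Y_z$, and
$S^{-s}\Pi_J\xi\to S^{-s}\xi$ weakly in $X_z$ for each $s\in\mathcal T$. The map
$\eta\mapsto(S^{-s}\eta)_{s\in\mathcal T}$ embeds $Y_z$ isometrically into
$c_0(\mathcal T,X_z)$, whose dual is $\ell_1(\mathcal T,X_z^*)$. Hence
$\Pi_J\xi\to\xi$ weakly in $Y_z$. Since $\overline Y$ is weakly closed and each
$\Pi_J\xi$ satisfies $\lambda_\infty=0$, we may assume that $\xi$ is supported on
finitely many positions.

By Fact \ref{column}, the finite sum $\sum_kS^kf_{d_\infty(k)}$ belongs to
$Y_z(\Ca)$. Subtracting it from $\xi$, we may also assume that $d_\infty=0$.

We claim that $\Theta_L\xi\to\xi$ in $Y_z$. This will finish the proof, because
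$\Theta_L\xi$ is finite. Consider the inequality of Fact \ref{level}. The set
$\{S^{-s}\xi;\ s\in\mathcal T\}$ is relatively compact in $X_z$, so
$\sum_{l>L}\|S^{-s}\xi\|^2_{z,l}\to0$ uniformly in $s\in\mathcal T$. Moreover,
$4^L[d_{L+1}]^2_{s-n_L}\le4^L\sum_k\|d_{L+1}(k)\|^2$, which tends to $0$ by
\eqref{rate}. This proves the claim.
\end{proof}

\subsection{Test orbits}
Put $f:=f_{(1,0)}$. For $i\in\N$, let $\xi^i$ be the finite configuration defined
by
\[
u_l(0)=(x_i,0)\quad\text{and}\quad d_l(-8n_i)=(1,0)\qquad\text{for }0\le l\le i,
\]
all the other values $u_l(k)$ and $d_l(k)$ being zero. Let
\[
\mathcal P_i:=\{0,\,4n_i,\,8n_i\}\cup\{n_l;\ l<i\}\cup\{8n_i-n_l;\ l<i\}.
\]

\begin{lemma}\label{orbits}
The following properties hold in $X_z$.
\begin{enumerate}[\rm(1)]
\item There is a constant $C_*$ such that $\|S^p\xi^i\|_z\le C_*$ for all
$i\in\N$ and $p\in\mathcal P_i$.
\item $S^{8n_i}\xi^i\to f$ as $i\to\infty$.
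\item If $i_r\to\infty$ and $(x_{i_r})$ converges in $\ell_2$, then $(\xi^{i_r})$
converges.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $p\in\mathcal P_i$, $p':=8n_i-p$ and $\eta:=S^p\xi^i$. The non-zero values of
$u_l$ in $\eta$ sit at position $p$, and those of $d_l$ at position $-p'$. We
have $\|\eta\|_{z,l}=0$ for $l>i$, and $U_l(\eta)=D_l(\eta)=0$ for $l<i$. Also
$R_i(\eta)=0$, and $Q_i(\eta)=0$ because $\Lambda_i(1,0)=(x_i,0)$. The remaining
quantities satisfy
\begin{align*}
V_l(\eta)&\le3\cdot2^{-l},\qquad P_l(\eta)\le\theta(p'-2n_l)&&(l\le i),\\
Q_l(\eta)+R_l(\eta)&\le4^{l+1}\bigl(\theta(p-4n_l)+\theta(p'-4n_l)\bigr)&&(l<i),\\
U_i(\eta)+D_i(\eta)&\le4^{i+1}\bigl(\theta(p-n_i)+\theta(p'-n_i)\bigr).
\end{align*}
Note that $p'\in\mathcal P_i$. By \eqref{gaps}, every element of $\mathcal P_i$
is at distance at least $n_l/2$ from $4n_l$ for $l<i$, and at distance at least
$n_i/2$ from $n_i$. Therefore
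\begin{equation}\label{domination}
\|\eta\|_{z,l}^2\le C\bigl(4^{-l}+16^lM^{-n_l}\bigr)+\theta(p'-2n_l)^2
\qquad(l\le i).
\end{equation}
Since $\sum_l\theta(p'-2n_l)^2\le\sum_{k\in\Z}\theta(k)^2$, this proves (1).

If $p\in\{0,8n_i\}$, the last term in \eqref{domination} is at most $M^{-4n_l}$.
So $\|\xi^i\|^2_{z,l}$ and $\|S^{8n_i}\xi^i\|^2_{z,l}$ are dominated by a
summable sequence which does not depend on $i$. Hence it is enough to check that,
for each fixed $l$,
\[
\lim_{i\to\infty}\|S^{8n_i}\xi^i-f\|_{z,l}=0\qquad\text{and}\qquad
\lim_{r,r'\to\infty}\|\xi^{i_r}-\xi^{i_{r'}}\|_{z,l}=0 .
\]
We use \eqref{local}. At levels $l$ and $l+1$, and for $i>l$, the first
difference has only bounded entries at position $8n_i$. For large $r$ and $r'$,
the second one has entries of norm $\|x_{i_r}-x_{i_{r'}}\|$ at position $0$, and
bounded entries at positions $-8n_{i_r}$ and $-8n_{i_{r'}}$. This proves (2) and
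(3).
\end{proof}

\subsection{From a conjugacy to a measure}

\begin{proof}[Proof of Proposition \ref{no}]
The vector $h(0)$ is fixed by $S_{z'}$, so $h-h(0)$ is again a conjugacy. Thus we
may assume that $h(0)=0$. Then $h$ maps $Y_z$ onto $Y_{z'}$, and $Y_z(B)$ onto
$Y_{z'}(B)$ for every $B$. Moreover, $h$ is a homeomorphism between the normed
spaces $Y_z$ and $Y_{z'}$. Indeed, if $\xi\in Y_z$, the set
$\{S^{-s}\xi;\ s\in\mathcal T\}\cup\{0\}$ is compact in $X_z$, so $h$ is
continuous at its points in a uniform way. The same applies to $h^{-1}$.

Choose $\varepsilon>0$ such that $\|h(\xi)\|_{z'}\le1$ whenever
$\|\xi\|_z\le C_*\varepsilon$, and put $g:=h(\varepsilon f)$.

\medskip\noindent
\textbf{Part 1.} \emph{The boundary equation.}

The configuration $\varepsilon f\in Y_z$ satisfies
$\lambda_\infty(0)=\varepsilon$, so by Lemma \ref{closure} it is not in the
closure of $Y_z(\Ca)$. Hence $g\in Y_{z'}$ is not in the closure of
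$Y_{z'}(\Ca)$. By Lemma \ref{closure} again, there is a position $k$ such that
the limit entry $(\lambda,\mu):=d_\infty(k)$ of $g$ satisfies $\lambda\ne0$. We
fix this $k$.

If $B$ is a clopen set and $z\notin B$, then $\varepsilon f\in Y_z(B)$ by Fact
\ref{column}. So $g\in Y_{z'}(B)$, and $\partial\mu(B)=\lambda\one_B(z')$ by
\eqref{pinned}. If $z\in B$, we apply this to $\Ca\setminus B$ and use that
$\partial\mu(\Ca)=0$. In both cases,
\begin{equation}\label{bdry}
\partial\mu(B)=\lambda\bigl(\one_B(z')-\one_B(z)\bigr).
\end{equation}

\medskip\noindent
\textbf{Part 2.} \emph{The function $\mu$ is a measure, and $|\mu|(F)=0$.}

Write $\eta^i:=h(\varepsilon\xi^i)=(m^i_l,\tau_l^i,\lambda_l^i,\mu_l^i)_l$, and
set
\[
t_{i,l}:=\tau^i_l(k),\qquad\nu_{i,l}:=\mu_l^i(k-8n_i),\qquad t_i:=t_{i,i},
\qquad\kappa:=M^{|k|}.
\]
By Lemma \ref{orbits}~(1), we have $\|S^p\eta^i\|_{z'}\le1$ for all
$p\in\mathcal P_i$. For each such $p$ we keep only one term of the norm, and we
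use \eqref{shift}. For $l<i$, this gives
\begin{align*}
|t_{i,0}|&\le\kappa&&\text{(from $V_0$, with $p=0$)},\\
|t_{i,l}-t_{i,l+1}|&\le\kappa2^{-l}&&\text{(from $U_l$, with $p=n_l$)},\\
\|\nu_{i,l}-\nu_{i,l+1}\|&\le\kappa2^{-l}&&\text{(from $D_l$, with $p=8n_i-n_l$)},\\
|t_i-\nu_{i,i}(A_i)|&\le\kappa2^{-i}&&\text{(from $Q_i$, with $p=4n_i$)}.
\end{align*}
So the sequence $(t_i)$ is bounded, and
\begin{equation}\label{uniform}
|t_i-t_{i,l}|\le2\kappa\,2^{-l}\quad\text{and}\quad
\|\nu_{i,i}-\nu_{i,l}\|\le2\kappa\,2^{-l}\qquad(l\le i).
\end{equation}

By Lemma \ref{orbits}~(2), $S^{8n_i}\eta^i=h(\varepsilon S^{8n_i}\xi^i)\to g$.
Hence, for each $l$, $\nu_{i,l}$ tends as $i\to\infty$ to the component
$\mu_l(k)$ of $g$. These components tend to $\mu$ as $l\to\infty$, so
\eqref{uniform} shows that $\nu_{i,i}\to\mu$ in $\mathcal M$. Since
$|t_i-\nu_{i,i}(A_i)|\to0$, condition (b1) of Lemma \ref{tests} is satisfied.

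Suppose now that $i_r\to\infty$ and that $(x_{i_r})$ converges. By Lemma
\ref{orbits}~(3), the sequence $(\eta^{i_r})$ converges in $X_{z'}$, so
$(t_{i_r,l})_r$ converges for each $l$. By \eqref{uniform}, $(t_{i_r})$ is a
Cauchy sequence. This is condition (b2).

By Lemma \ref{tests}~(b), $\mu$ is a measure and $|\mu|(F)=0$. A measure on $\Ca$
is determined by its values on clopen sets, so \eqref{bdry} means that
$\partial\mu=\lambda(\delta_{z'}-\delta_z)$. Fact \ref{boundary} now yields
$z\,E\,z'$.
\end{proof}

\section{Proofs of the main results}\label{END}

\subsection{Moving to a fixed Hilbert space}

\begin{proof}[Proof of Theorem \ref{main}]
Fix an orthonormal basis of $\mathcal U\oplus\mathcal D$. Let $(v_r)_{r\in\N}$
list, without repetition, the configurations having a single non-zero entry, this
entry being a vector of the basis. The $v_r$ are linearly independent and are
permuted by $S$. By \eqref{local} and Proposition \ref{chaotic}, they span a
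dense subspace of every $X_z$. Each scalar product
$\langle v_r,v_{r'}\rangle_z$ depends on $z$ only through finitely many of the
numbers $\one_{B_l}(z)$, so it is a continuous function of $z$.

Let $(v_r^z)$ be the orthonormal basis of $X_z$ obtained from $(v_r)$ by the
Gram--Schmidt process. Let $W_z:X_z\to\h$ be the unitary operator which sends
$(v_r^z)$ to a fixed orthonormal basis $(w_r)$ of $\h$, and put
$T_z:=W_zS_zW_z^{-1}$. By Proposition \ref{chaotic}, $T_z\in\mathfrak F_M(\h)$.

For each $r$, the vector $Sv_r^z$ is a linear combination of the $v^z_{r'}$,
where $r'$ runs over a finite set independent of $z$, with coefficients
continuous in $z$. So $z\mapsto T_zw_r$ is continuous. Since $\|T_z\|\le M$, the
map $z\mapsto T_z$ is strongly continuous. Propositions \ref{yes} and \ref{no}
complete the proof.
\end{proof}

\begin{proof}[Proof of Corollary \ref{complete}]
The relation $\cong$ is $\Sig$ by Fact \ref{upper}. Any standard Borel space is
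isomorphic to a Borel subset of $\Ca$, and a $\Sig$ equivalence relation on such
a subset extends, by equality, to a $\Sig$ equivalence relation on $\Ca$. So
completeness follows from Theorem \ref{main}.

Now let $Z\subseteq\Ca$ be a $\Sig$-complete set, and declare that $z\,E\,z'$ if
$z=z'$ or $z,z'\in Z$. If $z_0\in Z$, then $Z$ is the preimage of the conjugacy
class of $T_{z_0}$ under the continuous map $z\mapsto T_z$. Hence this class is
$\Sig$-complete.
\end{proof}

\subsection{Additional remarks}

\begin{remark}
Complex scalars play no role in the proofs. The results hold as well on a real
Hilbert space, which is the setting closest to that of \cite{KR}.
\end{remark}

\begin{remark}
Topological conjugacy is also a complete $\Sig$ equivalence relation on the
operators of any separable Banach space of the form $\h\oplus Z$, for instance
$L_p(0,1)$ with $1<p<\infty$. Fact \ref{upper} is unchanged, and one uses the
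operators $T_z\oplus\frac12I_Z$. The conjugacy of Proposition \ref{yes} is
extended by the identity on $Z$. In Section \ref{NO}, the fixed points and the
spaces $Y_z$ and $Y_z(B)$ are not affected by the new summand, and one takes for
$\eta^i$ the first coordinate of $h(\varepsilon\xi^i)$.
\end{remark}

\begin{remark}
The constructible elements of $\Ca$ form a $\Sig$ set. Apply Theorem \ref{main}
to the relation ``$z=z'$, or $z$ and $z'$ are both constructible''. We obtain a
strongly compact family of chaotic operators which are all conjugate to one
another if and only if every real is constructible. By the theorems of G\"odel
and Cohen, the latter statement is independent of ZFC, provided ZFC is
consistent.
\end{remark}

\section{A few questions}\label{QUESTIONS}

Theorem \ref{main} leaves room for classification results within smaller classes
of operators.

\begin{question}
What is the complexity of topological conjugacy for unitary operators? For normal
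operators? For compact operators?
\end{question}

\begin{question}
Is topological conjugacy a Borel relation on the set of scalar weighted backward
shifts on $\ell_2$?
\end{question}

\begin{question}
Is topological conjugacy a complete $\Sig$ equivalence relation on the operators
of every separable infinite-dimensional Banach space? Is it so on $\ell_p$ for
$p\ne2$?
\end{question}

\end{document}
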